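\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\boA}{\mathcal{A}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boQ}{\mathcal{Q}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\boZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Leb}{Leb}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Ruelle spectrum of smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

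\begin{document}

\begin{abstract}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface, with topological entropy $h>0$. We show that each ergodic measure of maximal entropy has a discrete Ruelle spectrum outside the disk of radius $e^{-h/2}$: correlations of smooth functions are finite sums of exponential terms, up to an error $e^{-(h/2-\epsilon)n}$. No hyperbolicity or genericity is assumed. We obtain the corresponding statement for the equilibrium states of every smooth potential with a pressure gap, and an expansion with square root error for the intersection numbers of iterated curves.
\end{abstract}

\maketitle

\section{Introduction, statements of results}

\subsection*{Ruelle resonances}
Let $f$ be a diffeomorphism of a compact manifold $M$, with an invariant probability measure $\mu$. The correlations of two smooth functions are the numbers
\[
 C_n(\phi,\psi)=\int \phi\cdot\psi\circ f^n\dd\mu .
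\]
Exponential mixing identifies the first term in their asymptotics. Ruelle resonances describe the following ones.

\begin{definition}\label{def:spectrum}
We say that $(f,\mu)$ has a discrete Ruelle spectrum outside the radius $\alpha_0$ if there are a set $\Res\subset\{\lambda\in\mathbb C:\alpha_0<|\lambda|\le1\}$ and, for each $\lambda\in\Res$, finitely many bilinear forms $c_{\lambda,j}$ of finite rank on $C^\infty(M)$, not all zero, with the following property. For each $\alpha>\alpha_0$, only finitely many $\lambda\in\Res$ satisfy $|\lambda|\ge\alpha$, and for all $\phi,\psi\in C^\infty(M)$,
\[
 C_n(\phi,\psi)=\sum_{|\lambda|\ge\alpha}\sum_j\lambda^n n^j c_{\lambda,j}(\phi,\psi)+o(\alpha^n).
\]
\end{definition}

For Gibbs measures of smooth uniformly hyperbolic maps, one can take $\alpha_0=0$, see \cite{Ru,BT,GL}. Faure, Gou\"ezel and Lanneau \cite{FGL} proved the same for linear pseudo-Anosov maps, with test functions vanishing near the singularities, and they computed the spectrum. If the map preserves the orientations of its foliations and has entropy $h$, the resonances other than $1$ are the numbers $e^{-kh}\xi$. Here $k\ge1$, and $\xi$ is an eigenvalue other than $e^{\pm h}$ of the action on the first cohomology group. Baladi \cite{Ba} and Forni \cite{Fo} obtained related results for nonlinear Anosov and pseudo-Anosov maps of surfaces.

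All these results use stable and unstable foliations which are uniformly transverse. Without them, the first question raised in \cite{FGL} comes back: is there a Ruelle spectrum at all? We answer it, in an explicit annulus, for the measures of maximal entropy of all smooth surface diffeomorphisms with positive entropy.

\subsection*{Smooth surface diffeomorphisms}
From now on, $f$ is a $C^\infty$ diffeomorphism of a closed connected surface $M$, and $h$ is its topological entropy. Measures of maximal entropy exist by Newhouse \cite{Ne}. When $h>0$, Buzzi, Crovisier and Sarig showed that there are finitely many ergodic ones \cite{BCS1}, and that they mix exponentially fast up to a period \cite{BCS2}. Luo and Yang \cite{LY} extended exponential mixing to a large class of equilibrium states, and Liao and Tong \cite{LT} study periodic orbits and zeta functions in this setting. The proofs of exponential mixing go through the symbolic dynamics of \cite{Sa2}. They give an error term $\alpha^n$ for some unspecified $\alpha<1$, and do not describe what lies beyond it.

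\begin{thm}\label{thm:mme}
Assume that $h>0$, and let $\mu$ be an ergodic measure of maximal entropy. Then $(f,\mu)$ has a discrete Ruelle spectrum outside the radius $e^{-h/2}$.
\end{thm}

The radius depends only on the entropy. It does not involve Lyapunov exponents or bounds on the derivatives, and $f$ may have homoclinic tangencies of any order, neutral periodic points, or infinitely many sinks or elliptic islands.

Theorem~\ref{thm:mme} is the case $V=0$ of the next result. For a continuous function $V$, let $P(V)$ be its topological pressure, and let $\beta(V)$ be the maximum of $\int V\dd\nu$ over all invariant probability measures $\nu$.

\begin{thm}\label{thm:main}
Let $V\in C^\infty(M,\R)$ satisfy $P(V)>\beta(V)$, and let $\mu$ be an ergodic equilibrium state of $V$. Then $(f,\mu)$ has a discrete Ruelle spectrum outside the radius $e^{-(P(V)-\beta(V))/2}$.
\end{thm}

The assumption $P(V)>\beta(V)$ says exactly that $V$ has no equilibrium state of zero entropy. When $\mu$ is mixing, the theorem contains exponential mixing, and the proof does not use \cite{BCS2,LY}.

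In contrast with \cite{FGL}, we do not compute the resonances. We also do not decide whether the factor $1/2$ is optimal. Half the entropy already appears as a threshold in the work of Burguet, Luo and Yang \cite{BLY} on the size of stable and unstable manifolds.

\subsection*{Intersection numbers}
If $\omega_1,\omega_2$ are closed $1$-forms on an oriented surface, then $\int\omega_1\wedge(f^n)^*\omega_2$ is a finite sum of exponential terms, given by the action on cohomology. It counts intersections with signs. Without signs, the growth rate is given by the entropy, as in Kozlovski's formula \cite{Ko}. We show that an expansion still holds, down to the square root of this growth.

\begin{thm}\label{thm:inter}
Let $u,v$ be smooth Morse functions on $M$, and let
\[
 \iota_n=\int_M|\dd u\wedge\dd(v\circ f^n)|=\iint\#\bigl(f^n\{u=s\}\cap\{v=t\}\bigr)\dd s\dd t .
\]
For each $\alpha>e^{h/2}$, there are finitely many complex numbers $\lambda_i$ with $|\lambda_i|\le e^h$, and polynomials $p_i$, such that $\iota_n=\sum_i p_i(n)\lambda_i^n+O(\alpha^n)$.
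\end{thm}

\subsection*{A quick sketch of the proof}
We use neither Markov partitions nor anisotropic spaces. We code orbits with a fine grid, translated randomly and independently at each time. The randomness makes the grid lines transverse under iteration. It also lets us write any smooth function exactly as an average of functions which are constant on cells.

Such a coding is far from Markov. Call a word singular if, on one of the components of its cylinder, the previous and the next letter cannot be chosen independently. The main step is to show that singular words are rare in a strong sense. Each of them has a center, such that the part on either side of the center determines the other part, up to a small number of choices. This is a fact of planar geometry. Split the word anywhere, and draw the boundaries of past cylinders in red and those of future cylinders in blue. By Euler's formula, almost all faces of the picture are quadrilaterals, unless there are many lenses. We prove that the number of lenses is almost linear in the number of arcs.

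An inclusion--exclusion formula then gives a renewal equation, whose terms involve only words covered by singular words. Reading such a word either forwards or backwards, we get half of its letters almost for free. This is the origin of the factor $1/2$. The analytic Fredholm theorem concludes the proof.

Several ingredients are borrowed. The control of curves is due to Yomdin \cite{Yo}, and our straight arcs are a variant of the bounded curves of Burguet \cite{Bu}. The inclusion--exclusion is a form of the cluster method of Goulden and Jackson \cite{GJ}, written with Boolean cumulants \cite{SW}. Operator renewal equations were brought to the study of correlations by Sarig \cite{Sa1}. The bound on lenses is in the spirit of the bounds of \cite{PST,KP} on tangencies between two families of disjoint curves. These do not apply here, since our curves cross.

\subsection*{Organization of the paper}
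Section~\ref{sec:grids} introduces the random coding, and Section~\ref{sec:singular} counts singular words. In Section~\ref{sec:renewal} we establish the renewal equation and prove Theorem~\ref{thm:inter}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:spectrum}.

\section{Random grids}\label{sec:grids}

We embed $M$ in some $\R^d$ so that the coordinates $x_1,\dots,x_d$ are Morse functions on $M$. A generic embedding has this property, and we may add any given Morse functions to the list of coordinates. Distances and norms are those of $\R^d$. Let $L_0\ge2$ be a bound for $\|Df^{\pm1}\|$. For an interval of integers $J$, with $|J|$ elements, the Bowen balls are
\[
 B_J(y,\delta_0)=\{x\in M:|f^tx-f^ty|\le\delta_0\text{ for all }t\in J\}.
\]
For $\gamma:[0,1]\to M$, put $\|\gamma\|_r=\max_{1\le s\le r}\|\gamma^{(s)}\|_\infty$. When we cut such a curve, the pieces are reparametrized affinely by $[0,1]$. We use the Landau--Kolmogorov inequality $\|g^{(s)}\|_\infty\le C_r(\|g\|_\infty+\|g^{(r)}\|_\infty)$, valid on $[0,1]$ for $s\le r$.

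\subsection{Curves in Bowen balls}
The following is a version of Yomdin's lemma. We give the proof because we need a lower bound on the lengths.

\begin{lem}\label{lem:yomdin}
For $r\ge2$, there are $\delta_0>0$ and $C$ with the following property. Let $\|\gamma\|_r\le1$, let $J$ be an interval containing $0$, and let $y\in M$. Then $\gamma^{-1}B_J(y,\delta_0)$ is covered by at most $CL_0^{2|J|/r}$ intervals, of length at least $C^{-1}(2L_0)^{-|J|}$, such that each corresponding piece $\tilde\gamma$ satisfies $\|f^t\circ\tilde\gamma\|_r\le1$ for all $t\in J$.
\end{lem}

\begin{proof}
Fix a large integer $l$ and let $F=f^l$. If $\delta_0$ is small and $\|\gamma\|_r\le\delta_0$, the chain rule gives $\|F\circ\gamma\|_r\le2L_0^l\delta_0$. Cut $\gamma$ into $\lceil(2L_0^l)^{1/r}\rceil$ equal pieces. On each of them, the $r$-th derivative of $F\circ\gamma$ is at most $\delta_0$, so $F\circ\gamma$ is $\delta_0$-close to a polynomial $Q$ of degree less than $r$. The set $\{|Q-Fy|\le2\delta_0\}$ consists of at most $r$ intervals. On each of them, the Landau--Kolmogorov inequality gives $\|F\circ\gamma\|_r\le C_r\delta_0$. Cutting again into a number of pieces depending only on $r$, we get $\|F\circ\gamma\|_r\le\delta_0$. An interval shorter than $(2L_0^l)^{-1}$ can be enlarged to this length, on which the last bound is automatic.

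We have covered the parameters where $|F\gamma-Fy|\le\delta_0$ by at most $C'_rL_0^{l/r}$ intervals, where $C'_r$ does not depend on $l$. Choose $l$ so that $C'_r\le L_0^{l/r}$. Now cut the initial curve into pieces of norm at most $\delta_0$, and iterate this step forwards, then backwards. At the times which are not multiples of $l$, the norms are $O(\delta_0)$, hence at most $1$.
\end{proof}

We write $S_nV=\sum_{t<n}V\circ f^t$.

\begin{cor}\label{cor:upper}
For any continuous $V$, we have $\limsup\frac1n\log\int e^{S_nV}\|Df^n\|\dd\Leb\le P(V)$.
\end{cor}

\begin{proof}
Slice a chart by lines in the two coordinate directions, and apply Lemma~\ref{lem:yomdin} to each line. The integral of $\|Df^n\|$ over $B_{[0,n]}(y,\delta_0)$ is then at most $CL_0^{2n/r}$, and this remains true for smaller radii. Sum over a cover by Bowen balls, and let $\delta_0\to0$ and $r\to\infty$.
\end{proof}

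\subsection{Walls and words}
Let $\delta>0$ be small. Let $(\omega_t)_{t\in\Z}$ be independent and uniformly distributed in $(\R/\delta\Z)^d$. The \emph{walls} at time $t$ are the sets
\[
 H_{t,k}=\{x\in M:x_k(f^tx)\in\omega_{t,k}+\delta\Z\},\qquad1\le k\le d.
\]
A \emph{letter} at time $t$ is an open cube $Q$ of the grid $\omega_t+\delta\Z^d$ which meets $M$. We also regard it as the subset $f^{-t}(Q\cap M)$ of $M$. A \emph{word} $w$ on $J$ is a choice of a letter $w_t$ for each $t\in J$. Its cylinder $[w]$ is the intersection of its letters, and $w$ is \emph{admissible} if $[w]\ne\emptyset$. To look at a set \emph{at time $c$} means to take its image under $f^c$.

Let $\rho(J)$ be the largest $\rho\le1$ satisfying the two following conditions.
\begin{enumerate}
\item For $t\in J$, the set $\omega_{t,k}+\delta\Z$ is at distance at least $\rho$ from the critical values of $x_k$.
\item For distinct pairs $(t,k)$ and $(t',k')$ with $t\le t'$ in $J$, we have $|\dd x_k\wedge\dd(x_{k'}\circ f^{t'-t})|\ge\rho$ on $f^t(H_{t,k}\cap H_{t',k'})$.
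\end{enumerate}
By the area formula, a map from $M$ to a two-dimensional torus sends the set where its Jacobian is less than $s$ to a set of measure at most $s\Leb(M)$. Therefore
\begin{equation}\label{eq:tail}
 \mathbb P(\rho(J)<s)\le C_\delta|J|^2s .
\end{equation}
In particular, almost surely, the walls are smooth closed curves, any two of them are transverse, and no three of them meet. We work on this event. The walls with times in $J$ form the \emph{arrangement} on $J$. Its vertices are the crossing points, its edges are the components of the rest of the walls, and its faces are the components of the cylinders.

Fix $L\ge2L_0$ such that the first two derivatives of $f^n$ are $O(L^{|n|})$, and such that $M$ is covered by $C(\delta_0)L^{|J|}$ Bowen balls of radius $\delta_0$, for any $\delta_0$ and $J$. For $J=[i,j]$, put
\[
 J^+=[i-1,j+1],\qquad\tau=\tau(J)=\rho(J^+)L^{-|J^+|}.
\]
At its own time, a wall has curvature at most $C/\rho$, and $|\dd x_k|\ge\rho/C$ on it. The chain rule gives the following bounds, for walls with times in $J^+$ seen at any time in $J^+$:
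\begin{equation}\label{eq:geom}
 \text{curvatures are at most }C\tau^{-3},\qquad\text{crossing angles are at least }\tau^3/C .
\end{equation}

\subsection{Local complexity}
We fix a finite family of charts with images in $[0,1]^2$, with the following property. For every point and every tangent direction at this point, one of the charts contains a ball of fixed radius around the point and gives the direction a slope at most $1/2$ in absolute value.

Given $r$, put $\sigma=c_0\tau^9$ and $\eta_0=c_1\sigma^{3/(r-1)}$, where $c_0$ and $c_1$ are small constants. We call an arc \emph{straight} if it has a parametrization by $[0,1]$ such that
\[
 \|\gamma'\|_\infty\le\eta_0,\qquad\|\gamma^{(s)}\|_\infty\le\eta_0^{s-1}\min|\gamma'|\quad(2\le s\le r).
\]
Its direction then varies by $O(\eta_0)$. Suppose that it is the graph of a function $p$ with $|p'|\le1$ in one of our charts. After a dilation of ratio $\eta_0/\min|\gamma'|$, it becomes the graph of a function with bounded $C^r$ norm over an interval of length $O(\eta_0)$. By Taylor's formula, if $c_1$ is small,
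\begin{equation}\label{eq:poly}
 \|p-Q\|_\infty\le\sigma^3\quad\text{and}\quad\|p'-Q'\|_\infty\le\sigma^3\quad\text{for some polynomial $Q$ of degree less than }r.
\end{equation}

\begin{prop}\label{prop:local}
Let $\theta>0$. If $r$ is large, there is $\delta_0>0$ such that, for every $\delta$, the following holds with a constant $C$ independent of $\omega$ and $J$. Let $K\subset J^+$ be an interval, $c\in K$ and $y\in M$. The part of the arrangement on $K$ which lies in $B_K(y,\delta_0)$ is covered by arcs of walls which are straight at time $c$. The number of these arcs, plus the number of vertices on them counted with multiplicity, is at most $C\tau^{-\theta}$.
\end{prop}

\begin{proof}
By the Morse lemma, a wall at its own time is covered by $C\log(2/\rho(J^+))$ arcs with $\|\gamma\|_r\le1$ and $|\gamma'|\ge\rho(J^+)/C$. Apply Lemma~\ref{lem:yomdin} to each of them. We get at most $C\log^2(1/\tau)\,\tau^{-2/r}$ arcs, which have norm at most $1$ and speed at least $\tau^2/C\ge\sigma$ at all times in $K$.

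Along such an arc, the function $g=x_k\circ f^t$ satisfies $|g^{(r)}|\le1$. By \eqref{eq:geom}, we have $|g'|\ge\tau^6/C\ge\sigma$ at each crossing with $H_{t,k}$. If $g$ takes the same value $r$ times on an interval of length $l$, then $|g'|\le l^{r-1}$ there by Rolle's theorem. Hence the arc contains at most $C|K|\sigma^{-1/(r-1)}$ vertices.

It remains to make the arcs straight at time $c$. Cutting into $O(\sigma^{-1/(r-1)})$ pieces, we obtain $\|\gamma^{(r)}\|_\infty\le\frac14\min|\gamma'|$. Then $\gamma'$ is within $\frac14\min|\gamma'|$ of a polynomial of degree less than $r$. So we can cut into $O(\log(1/\sigma))$ further pieces, on which $|\gamma'|$ varies by a factor at most $4$. The Landau--Kolmogorov inequality for $\gamma'$ now gives $\|\gamma\|_r\le C\min|\gamma'|$. A last cut into $O(1/\eta_0)$ equal pieces gives straight arcs. All the factors we have met are powers of $\log(1/\tau)$ or of the form $\tau^{-O(1/r)}$.
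\end{proof}

We now fix the parameters, which will be used until the end of Section~\ref{sec:renewal}. Let $V$ be a smooth function with $P\coloneqq P(V)\ge\max V$, and let $\epsilon>0$. Choose $\theta\le1/240$ with $3\theta\log L<\epsilon$. Then choose $r$ and $\delta_0$ as in Proposition~\ref{prop:local}, with $\delta_0$ so small that $V$ varies by at most $\epsilon$ at distance $2\delta_0$. Finally, choose $\delta$ so small that the closure of any cylinder on an interval $J$ lies in a ball $B_{J^+}(y,\delta_0)$ and is not all of $M$. One more smallness condition on $\delta$ will appear in \eqref{eq:gbar}. Define
\[
 X(J)=C_0\,\tau(J)^{-3\theta},
\]
where $C_0$ is a large constant. This random variable is nondecreasing in $J$, and depends only on the $\omega_t$ with $t\in J^+$. By \eqref{eq:tail},
\begin{equation}\label{eq:moment}
 \|X(J)\|_{L^{40}}\le Ce^{\epsilon|J|}.
\end{equation}
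For a letter $Q$, put $\bar g(Q)=\exp(\epsilon+\max_{\bar Q\cap M}V)$.

\begin{cor}\label{cor:count}
Let $J=[i,j]$.
\begin{enumerate}
\item A cylinder on $J$ has at most $X(J)$ components. So does its intersection with a wall at time $i-1$, with a wall at time $j+1$, or with both.
\item The sum of $\prod_{t\in J}\bar g(w_t)$ over the admissible words on $J$ is at most $X(J)e^{(P+3\epsilon)|J|}$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition~\ref{prop:local}, a Bowen ball meets at most $C\tau^{-\theta}$ edges and vertices of the corresponding arrangement. Each component in (1) contains or borders such an edge or vertex, and an edge borders at most two faces. This proves (1).

For (2), cover $M$ by balls $B_J(y,\delta_0)$ such that the sum of $\exp\sum_{t\in J}V(f^ty)$ over their centers is at most $Ce^{(P+\epsilon)|J|}$. Each nonempty cylinder borders an edge. So the cylinders can be assigned to balls which meet their closure, with at most $C\tau^{-\theta}$ cylinders for each ball. If $[w]$ is assigned to the ball centered at $y$, then $\bar g(w_t)\le e^{V(f^ty)+2\epsilon}$.
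\end{proof}

\section{Singular words}\label{sec:singular}

\subsection{Centers of singular words}
A \emph{test set} at time $t$ is a letter at time $t$ or a wall at time $t$.

\begin{definition}
A word $w$ on $J=[i,j]$ is regular if the following holds for every component $U$ of $[w]$ and all test sets $S$ at time $i-1$ and $S'$ at time $j+1$: each component of $U\cap S$ meets each component of $U\cap S'$ in a nonempty connected set. Otherwise, $w$ is singular.
\end{definition}

The goal of this section is the next proposition.

\begin{prop}\label{prop:sparse}
Let $J=[i,j]$ and $i\le c<j$. Let $\boA$ be a set of words on $[i,c]$, and $\boB$ a set of words on $[c+1,j]$. Then at most $X(J)(\#\boA+\#\boB)$ words $ab$ with $a\in\boA$ and $b\in\boB$ are singular.
\end{prop}

We will only use it through the following consequence.

\begin{cor}\label{cor:center}
One can assign to each singular word on $J=[i,j]$ a center $c\in J$ with the following property. For each $c$, at most $2X(J)$ singular words with center $c$ have given letters on $[i,c]$, and at most $2X(J)$ have given letters on $[c,j]$.
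\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:center} assuming Proposition~\ref{prop:sparse}]
For $i\le c<j$, regard the singular words as the edges of a bipartite graph, joining their restrictions to $[i,c]$ and to $[c+1,j]$. By the proposition, every nonempty subgraph has a vertex of degree at most $2X(J)$. Removing such vertices one after the other, we orient the graph with outgoing degrees at most $2X(J)$.

Say that $c$ is forward for $w$ if the edge $w$ leaves its restriction to $[i,c]$, and backward otherwise. Declare $j$ to be forward and $i-1$ to be backward. Let the center of $w$ be the smallest forward $c$. Then $c$ is forward and $c-1$ is backward, which gives the two bounds.
\end{proof}

\subsection{Counting lenses}
Consider $N$ functions of class $C^1$, each defined on a compact subinterval of $[0,1]$, with values in $[0,1]$ and slope at most $1$ in absolute value. Each of them is colored red or blue, and two graphs of the same color meet only at common endpoints. A \emph{lens} is the open region between a red graph $p$ and a blue graph $q$ over an interval $(s,t)$, where $p=q$ at $s$ and $t$ and nowhere in between, provided that this region meets none of the graphs. Its \emph{height} is the maximum of $|p-q|$ on $(s,t)$.

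\begin{lem}\label{lem:lens}
Let $D\ge1$, $A\ge1$ and $\theta'>0$. There is $C$ such that the following holds for all $0<\sigma\le1/4$. Assume that $N\le A/\sigma$, and that each function is $\sigma^3$-close, together with its derivative, to a polynomial of degree at most $D$. Then there are at most $C\sigma^{-\theta'}N$ lenses of height at least $\sigma$.
\end{lem}

\begin{proof}
We only consider lenses of height at least $\sigma$. Two graphs $p$ and $q$ bound at most $D$ of them, since the polynomial approximating $p-q$ takes one of the values $\pm\sigma/2$ twice over each lens. We may therefore assume that $\sigma$ is small, and also that $\theta'\le1$. Put $\eta=\sigma^{\theta'/2}$ and $\ell=\log(1/\sigma)$.

For each lens, choose a point where $|p-q|$ is maximal, and call it the \emph{apex}. We have $p'=q'$ there, and the apex is at distance at least $\sigma/2$ from $s$ and $t$. Two lenses on the same side of the same graph lie over disjoint intervals, so their apexes are at distance at least $\sigma$.

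\emph{First step: away from a few points, nearby graphs of the same color are almost parallel.}
Write the domain of each function, except for two end pieces shorter than $\sigma/4$, as a union of $O(\ell)$ dyadic intervals with disjoint interiors. The functions of a given color which use a given dyadic interval $\Delta$ form a \emph{class}. They are ordered on $\Delta$, say $q_0\le q_1\le\cdots$.

For each interval of indices of the form $[k2^l,(k+1)2^l]$, consider $g=q_{(k+1)2^l}-q_{k2^l}\ge0$. Let $G$ be a polynomial of degree at most $D$ which is $2\sigma^3$-close to $g$ with its derivative. Then $G+\sigma^2$ is positive on $\Delta$. Let $Z$ be the set of real parts of its complex roots. Taking the logarithmic derivative of $G+\sigma^2$, we get on $\Delta$
\[
 |g'(x)|\le C\,\frac{g(x)+\sigma^2}{\min(1,\dist(x,Z))}.
\]
Attach $Z$ to all the functions $q_b$ such that $b$ is within distance $2^l$ of the interval of indices. For a function $q$, let $Z(q)$ consist of all the points attached to it in all its classes, together with the endpoints of its dyadic intervals. Then $\#Z(q)=O(\ell^2)$.

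Any interval of indices $[b,b']$ is a union of $O(\ell)$ intervals of the above form, each within its own length of $b$ or of $b'$. Adding the corresponding inequalities, we obtain, for $q$ and $\tilde q$ in the same class and $x\in\Delta$,
\begin{equation}\label{eq:parallel}
 |q'(x)-\tilde q'(x)|\le C\,\frac{|q(x)-\tilde q(x)|+\sigma}{\dist(x,Z(q)\cup Z(\tilde q))}.
\end{equation}

\emph{Second step: localization.}
Assign a lens with apex $x$ to $p$ if $\dist(x,Z(p))\le\dist(x,Z(q))$, and to $q$ otherwise. By symmetry, it is enough to bound the number of lenses assigned to a given red function $p$ and lying below it. At most $\#Z(p)$ of them have their apex within $\sigma/4$ of $Z(p)$. The rest of the domain of $p$ can be cut into $O(\ell^3/\eta)$ intervals $Y$ with $|Y|\le\eta\dist(Y,Z(p))$.

Fix such an interval. If a lens assigned to $p$ has its apex in $Y$, its blue function $q$ satisfies $\dist(Y,Z(q))\ge|Y|/(2\eta)$. In particular, $Y$ lies in the interior of one of the dyadic intervals of $q$. There are $O(\ell)$ possibilities for this dyadic interval. We fix it, and show that the number of blue functions which remain is bounded. This will prove the lemma, since $\ell^4/\eta=O(\sigma^{-\theta'})$.

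For any two of these functions, \eqref{eq:parallel} gives
\begin{equation}\label{eq:parallel2}
 |q'-\tilde q'|\le C\eta\,(|q-\tilde q|+\sigma)/|Y|\quad\text{on }Y.
\end{equation}
Hence $|q-\tilde q|+\sigma$ varies by a factor at most $2$ on $Y$. For each function $q$, choose one of its lenses, with apex $x_q\in Y$.

\emph{Third step: a recursion of bounded depth.}
The \emph{width} of a nonempty set $\boQ$ of these functions is
\[
 b=\sigma+\max_{q,\tilde q\in\boQ}\max_Y|q-\tilde q|\in[\sigma,2].
\]
We claim that $\boQ$ is a union of at most $D$ singletons and at most $D$ sets of width at most $C\eta b$. Since $C\eta\le\sigma^{\theta'/4}$, this can be iterated only $O(1/\theta')$ times, and the required bound follows.

Fix $q_*\in\boQ$ and let $g=p-q_*$. For $q\in\boQ$, we have $g'(x_q)=(q-q_*)'(x_q)$, so $|g'(x_q)|\le C\eta b/|Y|$ by \eqref{eq:parallel2}. Replacing $g$ by its polynomial approximation, we see that the points $x_q$ lie in at most $D$ intervals $Y'\subset Y$ on which $|g'|\le C\eta b/|Y|$. By \eqref{eq:parallel2} again, each function $p-q$ with $q\in\boQ$ varies by at most $C\eta b$ on such an interval.

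Fix $Y'$, and let $q_-$ be the lowest function whose apex lies in $Y'$. Let $q$ be another such function. Since the lens of $q_-$ meets no graph, we have $p-q\le0$ at $x_{q_-}$. On the other hand, $p-q\ge\sigma$ at $x_q$. Therefore $\sigma\le C\eta b$, and $|p-q|\le C\eta b$ on $Y'$. So, apart from $q_-$, the functions with apex in $Y'$ differ by at most $C\eta b$ on $Y'$. By \eqref{eq:parallel2}, they form a set of width at most $C\eta b$. This proves the claim.
\end{proof}

\subsection{Euler's formula}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
We may assume that $\boA$ and $\boB$ are nonempty and consist of admissible words. We look at everything at time $c$.

The \emph{red graph} is the union, over $a\in\boA$, of the parts of the walls with times in $[i-1,c]$ which lie in the closure of $[a]$. It is a union of closed edges of the arrangement on $[i-1,c]$. Cover it by straight arcs, applying Proposition~\ref{prop:local} to each $a$. \emph{Mark} the points of the red graph which are vertices of this arrangement or endpoints of these arcs. Define the blue graph and its marks in the same way, using $\boB$ and the walls with times in $[c+1,j+1]$. The total number $n_0$ of marks satisfies
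\[
 n_0\le C\tau^{-\theta}(\#\boA+\#\boB).
\]
The marks cut each graph into subarcs of straight arcs, at most $2n_0$ in all. There are at most $C\tau^{-1-\theta}$ admissible words on each side, by the proof of Corollary~\ref{cor:count} and the choice of $L$. Hence $n_0=O(1/\sigma)$.

Let $\Gamma$ be the union of the two graphs. Its vertices are the marks, which have degree between $2$ and $4$, and the unmarked red--blue crossings, which have degree $4$. For a component $F$ of $M\setminus\Gamma$, let $k(F)$ be its number of corners at unmarked crossings. Euler's formula gives
\begin{equation}\label{eq:euler}
 \sum_F\Bigl(\chi(F)-\frac{k(F)}4\Bigr)=\chi(M)+\sum_{\text{marks}}\Bigl(\frac{\deg}2-1\Bigr)\ge\chi(M).
\end{equation}
At most $4n_0$ components have a mark on their boundary, and each of them contributes at most $1$. For any other component, each boundary curve has a positive even number of corners, because colors alternate and every closed curve of one color contains a mark. Such a component is of one of three types.
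\begin{itemize}
\item It is a disk with two corners, which we call a \emph{bigon}. It contributes $1/2$.
\item It is a disk with four corners, which we call \emph{normal}. It contributes $0$.
\item It contributes at most $-1/2$.
\end{itemize}
By \eqref{eq:euler}, the number of components which are not normal is at most twice the number of bigons, plus $Cn_0$.

The two sides of a bigon are subarcs of straight arcs, with the same endpoints. So in one of our charts both arcs are graphs of slope at most $1$, and the bigon is a lens. By \eqref{eq:geom}, the two slopes differ by at least $\tau^3/C$ at a corner, and the second derivatives are at most $C\tau^{-3}$. The height is therefore at least $\tau^9/C\ge\sigma$. In each chart, apply Lemma~\ref{lem:lens} to all the red and blue subarcs which are graphs of slope at most $1$, using \eqref{eq:poly} and $\theta'=\theta/9$. We find at most $C\tau^{-\theta}n_0$ bigons. If $C_0$ is large, at most $X(J)(\#\boA+\#\boB)$ components are not normal.

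Distinct words have disjoint cylinders. So it remains to show that $ab$ is regular if all the components of $M\setminus\Gamma$ contained in $[ab]$ are normal. Let $U$ be a component of $[ab]$. Its boundary lies in $\Gamma$. Inside $U$, the red graph consists exactly of the walls at time $i-1$, and the blue graph of the walls at time $j+1$.

Crossing a wall with time in $J$ changes a letter. Hence $\bar U$ is a surface with boundary and with convex corners. It is tiled by quadrilaterals whose sides alternate in color, four of them meeting at each interior vertex. Give each tile the metric of a unit square. Then $\bar U$ is flat, and its boundary is geodesic except for right angles, of which there is at least one. By the Gauss--Bonnet formula, it is a disk with four right angles. Thus $\bar U$ is a rectangle with its standard tiling, the red lines running in one direction and the blue lines in the other.

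The components of $U\cap S$ are then red lines or strips between consecutive red lines. Likewise, the components of $U\cap S'$ are blue lines or blue strips. Any two of them meet in a nonempty connected set.
\end{proof}

\section{A renewal equation}\label{sec:renewal}

\subsection{Smooth functions as averages}
Extend each $\Phi\in C^\infty(M)$ to a compactly supported smooth function on $\R^d$, linearly in $\Phi$. For a cube $Q=y+(0,\delta)^d$, put
\[
 g_\Phi(Q)=\delta^d\sum_{k\in\Z_{\ge0}^d}\partial_1\cdots\partial_d\Phi(y-\delta k).
\]
Let $x\in M$. The corner $y$ of the cube of a random grid containing $x$ is uniformly distributed in $x-(0,\delta)^d$. So the expectation of $g_\Phi$ on this cube is the integral of $\partial_1\cdots\partial_d\Phi$ over $x+(-\infty,0)^d$, which is exactly $\Phi(x)$. Moreover, $g_\Phi(Q)$ is a Riemann sum, equal to $\Phi(y)+O(\delta)$. We take $\delta$ so small that, for all letters,
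\begin{equation}\label{eq:gbar}
 |g_{e^V}|\le\bar g .
\end{equation}
For any $\Phi$, we also have $|g_\Phi|\le C(\Phi)\bar g$.

Let $1\le p,q\le d$, and denote by $w_t(x)$ the letter at time $t$ containing $x$. Apply the area formula to average over $\omega_{-1}$ and $\omega_n$, and then average over the other times. We get
\begin{multline}\label{eq:crofton}
 \int_M\prod_{t=0}^{n-1}\Phi_t\circ f^t\;\bigl|\dd(x_p\circ f^{-1})\wedge\dd(x_q\circ f^n)\bigr|\\
 =\delta^2\,\E\sum_{x\in H_{-1,p}\cap H_{n,q}}\prod_{t=0}^{n-1}g_{\Phi_t}(w_t(x)).
\end{multline}
When $\Phi_t=1$, we may replace $g_{\Phi_t}$ by $1$.

\subsection{Cumulants}
Let $m$ be a large integer, chosen after all the previous parameters. Divide time into the blocks $I_k=[km,km+m-1]$. Write $n=Nm+j$ with $N\ge1$ and $0\le j<m$. We consider sequences of sets $U_{-1},U_0,\dots,U_N$ of the following form:
\begin{itemize}
\item $U_{-1}=H_{-1,p}$;
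\item for $0\le k<N$, the set $U_k$ is a face of the arrangement on $I_k$;
\item $U_N$ is the intersection of $H_{n,q}$ with a nonempty cylinder on $[Nm,n-1]$ (with no condition if $j=0$).
\end{itemize}
Such a sequence determines a word $w$ on $[0,n-1]$, which need not be admissible. For $-1\le k<l\le N$, let $T_{k,l}$ be the interval of times of the letters involved in $U_k,\dots,U_l$. Let $W_{k,l}$ be the number of components of $U_k\cap\dots\cap U_l$. By Corollary~\ref{cor:count}, we have $W_{k,l}\le X(T_{k,l})$.

Define the cumulants by the first of the two equivalent formulas
\begin{equation}\label{eq:cumulant}
 \kappa_{k,l}=\sum(-1)^{s-1}\prod_{i=1}^sW_{k_{i-1},k_i},\qquad W_{k,l}=\sum\prod_{i=1}^s\kappa_{k_{i-1},k_i}.
\end{equation}
Both sums run over all subdivisions $k=k_0<\dots<k_s=l$. Note that $\kappa_{k,l}$ depends only on $U_k,\dots,U_l$.

\begin{lem}\label{lem:vanish}
Assume that $\kappa_{k,l}\ne0$. Then, for each $k<c<l$, there is an interval $J$ with $I_c\subset J\subset T_{k,l}$ on which $w$ is singular.
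\end{lem}

\begin{proof}
Suppose that there is no such interval for some $c$. We show that
\begin{equation}\label{eq:product}
 W_{a,b}=W_{a,c}W_{c,b}\qquad(k\le a<c<b\le l).
\end{equation}
In the formula for $\kappa_{k,l}$, each subdivision without $c$ then cancels the one obtained by adding $c$, so that $\kappa_{k,l}=0$.

Let $A$ be a component of $U_a\cap\dots\cap U_c$, and $B$ a component of $U_c\cap\dots\cap U_b$. It is enough to show that $A\cap B$ is nonempty and connected. The sets $U_a,\dots,U_b$ prescribe one test set at each time of an interval, and these are letters except possibly at the two ends. For $i\le\min I_c$ in this interval, let $A_i$ be the component containing $A$ of the intersection of the test sets with times from $i$ to $\max I_c$. Define $B_{i'}$ for $i'\ge\max I_c$ symmetrically.

We show by induction that $A_i\cap B_{i'}$ is nonempty and connected. This is clear if $i=\min I_c$ or $i'=\max I_c$, since one of the two sets is then $U_c$ and contains the other. Assume it for the pairs $(i,i')$, $(i-1,i')$ and $(i,i'+1)$. Then $U=A_i\cap B_{i'}$ is a component of the cylinder of $w$ on $[i,i']$. The sets $A_{i-1}\cap B_{i'}$ and $A_i\cap B_{i'+1}$ are components of the intersections of $U$ with test sets at times $i-1$ and $i'+1$. Since $w$ is regular on $[i,i']$, their intersection $A_{i-1}\cap B_{i'+1}$ is nonempty and connected. This proves \eqref{eq:product}.
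\end{proof}

The next proposition is where the factor $1/2$ appears. Define
\[
 \Theta_{k,l}=\sum_{U_k,\dots,U_l}|\kappa_{k,l}|\prod_{t\in T_{k,l}}\bar g(w_t),\qquad R_0=\exp\Bigl(-m\Bigl(\frac{P+\max V}2+20\epsilon\Bigr)\Bigr).
\]

\begin{prop}\label{prop:cluster}
If $m$ is large enough, there is $C_m$ such that $\|\Theta_{k,l}\|_{L^2}\le C_mR_0^{-(l-k)}$ for all $N$, $j$, $k$ and $l$.
\end{prop}

\begin{proof}
Write $e=l-k$ and $T=T_{k,l}$. This interval meets at most $e+1$ blocks and contains $e-1$ interior ones. By \eqref{eq:cumulant}, $|\kappa_{k,l}|$ is at most the sum, over fewer than $2^e$ subdivisions, of $\prod_iX(T_{k_{i-1},k_i})$. A given word comes from at most $\prod X(I_c)$ sequences, the product being over the blocks which meet $T$. It remains to count, with their weights, the words which are admissible on each block and satisfy the conclusion of Lemma~\ref{lem:vanish}.

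For such a word, extract from the intervals given by the lemma a minimal family $J_1,\dots,J_s$ covering the interior blocks. No time belongs to three of them, and each has length at least $m$. Hence $s\le2(e+1)$, and each block meets at most four of them. Let $c_i\in J_i$ be the centers given by Corollary~\ref{cor:center}. We call $(J_i,c_i)_{i\le s}$ the \emph{pattern} of the word.

If $m$ is large, there are at most $\exp(3\epsilon(e+1)m)$ patterns. Indeed, the left and right endpoints form two subsets of $T$ with at most $2(e+1)$ elements, and the centers can be chosen in $\prod|J_i|\le\exp(\epsilon\sum|J_i|)$ ways.

Fix a pattern. Let $T^+$ be the union of the intervals $(c_i,\max J_i]$, and $T^-$ the union of the intervals $[\min J_i,c_i)$. Then $|T^+|+|T^-|\ge(e-1)m-s$. The two cases being symmetric, assume that
\[
 |T^+|\ge\frac{(e-1)m-s}2 .
\]
First choose the letters outside $T^+$. In each block, they occupy at most five intervals, on which the word is admissible. By Corollary~\ref{cor:count}, their total weight is at most
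\[
 \exp\bigl((P+3\epsilon)(|T|-|T^+|)\bigr)\prod_cX(I_c)^5 .
\]
Then go through the intervals $J_i$ in the order of increasing centers. When we reach $J_i$, all the letters up to time $c_i$ are known. By Corollary~\ref{cor:center}, there are at most $2X(J_i)$ possibilities for the rest of $J_i$. Each letter in $T^+$ has weight at most $\exp(\max V+\epsilon)$. So the words with this pattern have total weight at most
\[
 \exp\bigl((P+3\epsilon)|T|-(P-\max V)|T^+|\bigr)\prod_cX(I_c)^5\prod_i2X(J_i).
\]
For large $m$, the exponential factor is at most $C_m\exp\bigl(em(\frac{P+\max V}2+4\epsilon)\bigr)$.

Altogether, for a fixed subdivision and a fixed pattern, we have a product of at most $9(e+1)$ random variables $X(J)$. The intervals $J$ have total length at most $10(e+1)m$, and each time belongs to at most $20$ of the intervals $J^+$. These can therefore be sorted into $20$ families of pairwise disjoint intervals, and within a family the variables are independent. By H\"older's inequality and \eqref{eq:moment}, the $L^2$ norm of the product is at most
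\[
 \prod\|X(J)\|_{L^{40}}\le C^{9(e+1)}\exp\bigl(10\epsilon(e+1)m\bigr),
\]
where $C$ does not depend on $m$. We sum over subdivisions and patterns. If $m$ is large, all the factors of the form $C^e$ are at most $\exp(\epsilon em)$, and the result follows.
\end{proof}

\subsection{The renewal operator}
A \emph{state} on the block $I_k$ is a pair $s_k=((\omega_t)_{t\in I_k},U_k)$. Shifting time identifies the states on all blocks with the points of a single measure space $\boS$. Its measure is the law of the grids times the counting measure on faces. The initial and final data $s_{-1}$ and $s_N$ are treated in the same way: integrating over them means averaging over the grids they involve and summing over the possible sets.

Let $\bG$ be a function on $\boS$ with values in square matrices. Define
\begin{align*}
 \boK(s_0,s)&=\sum_{l\ge1}\int\kappa_{0,l}\,\bG(s_1)\cdots\bG(s_l)\dd s_1\cdots\dd s_{l-1}&&(s_l=s),\\
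 \mathbf a(s)&=\sum_{l\ge0}\int\kappa_{-1,l}\,\bG(s_0)\cdots\bG(s_l)\dd s_{-1}\cdots\dd s_{l-1}&&(s_l=s),\\
 \mathbf b(s_0)&=\sum_{N\ge1}\int\kappa_{0,N}\,\bG(s_1)\cdots\bG(s_{N-1})\dd s_1\cdots\dd s_N,\\
 \mathbf e&=\sum_{N\ge1}\int\kappa_{-1,N}\,\bG(s_0)\cdots\bG(s_{N-1})\dd s_{-1}\cdots\dd s_N.
\end{align*}
In the first two lines $s_l$ is an ordinary state. In the last two, $s_N$ is the final datum, with a fixed value of $j$. Insert the second formula of \eqref{eq:cumulant}, and use that consecutive cumulants share exactly one state. We obtain the renewal equation
\begin{equation}\label{eq:renewal}
 \sum_{N\ge1}\int W_{-1,N}\,\bG(s_0)\cdots\bG(s_{N-1})\dd s_{-1}\cdots\dd s_N=\mathbf e+\langle\mathbf a,(1-\boK)^{-1}\mathbf b\rangle,
\end{equation}
where the bracket is the bilinear pairing of $L^2(\boS)$.

Let $G(s)$ be the product of $g_{e^V}$ over the letters of $s$, or $G=1$ in the case $V=0$ of Theorem~\ref{thm:inter}. Take first $\bG=zG$. Consider the $l$-th term of $\boK$, and sum its absolute value over the first and last faces. The result is at most $C_m|z|^l$ times the conditional expectation of $\Theta_{0,l}$ given the grids on $I_0$ and $I_l$. Since the $\ell^2$ norm is bounded by the $\ell^1$ norm, this term has Hilbert--Schmidt norm at most $C_m|z|^l\|\Theta_{0,l}\|_{L^2}$.

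By Proposition~\ref{prop:cluster}, $\boK=\boK(z)$ is thus a holomorphic family of Hilbert--Schmidt operators on $L^2(\boS)$ for $|z|<R_0$. In the same way, $\mathbf a$ and $\mathbf b$ are holomorphic with values in $L^2(\boS)$, and $\mathbf e$ is holomorphic. The same bounds justify \eqref{eq:renewal} for small $z$. Since $\boK(0)=0$, the analytic Fredholm theorem gives the following.

\begin{prop}\label{prop:fredholm}
The operator $\boR(z)=(1-\boK(z))^{-1}$ is meromorphic in $|z|<R_0$, and the coefficients of its polar parts have finite rank.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:inter}]
Take $V=0$, $x_p=u$, $x_q=v$ and $G=1$. By \eqref{eq:crofton}, the left-hand side of \eqref{eq:renewal} is $\delta^{-2}\sum_N\iota_{Nm+j+1}z^N$. It is therefore meromorphic for $|z|<R_0$, for each $j<m$. So $\sum\iota_n\xi^n$ is meromorphic for $|\xi|<e^{-h/2-20\epsilon}$. It is holomorphic for $|\xi|<e^{-h}$ by Corollary~\ref{cor:upper}. As $\epsilon$ is arbitrary, Cauchy's formula gives the expansion.
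\end{proof}

\section{The Ruelle spectrum of equilibrium states}\label{sec:spectrum}

We will use three known facts about $C^\infty$ surface diffeomorphisms. Recall that an ergodic measure with positive entropy is hyperbolic, by Ruelle's inequality.
\begin{enumerate}
\item[(a)] The entropy is an upper semicontinuous function of the invariant measure \cite{Ne}. Consequently, $h(\nu)=\inf\{P(V')-\int V'\dd\nu\}$, where the infimum is over continuous $V'$ \cite[Theorem~9.12]{Wa}.
\item[(b)] Let $\nu$ be ergodic with positive entropy, let $V$ be continuous and let $\epsilon>0$. There is a compact invariant uniformly hyperbolic set on which $V$ has pressure at least $h(\nu)+\int V\dd\nu-\epsilon$. This is Katok's horseshoe theorem \cite{Ka}, see \cite{Ge}.
\item[(c)] A compact invariant transitive set carries at most one ergodic equilibrium state with positive entropy for a given H\"older potential \cite[Main Theorem Revisited]{BCS1}.
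\end{enumerate}

\subsection{Reduction to a unique equilibrium state}
Let $V$ and $\mu$ be as in Theorem~\ref{thm:main}. Let $\chi\ge0$ be a smooth function vanishing exactly on $\supp\mu$, and put $\tilde V=\frac1kS_kV-\chi$. Then $P(\tilde V)=P(V)$. The equilibrium states of $\tilde V$ are those of $V$ which are carried by the transitive set $\supp\mu$. Their ergodic components have entropy at least $P(V)-\beta(V)>0$. By (c), $\mu$ is the only one.

Moreover, $\max\tilde V\le\frac1k\max S_kV$, which tends to $\beta(V)$ as $k\to\infty$. So it is enough to prove the following statement.

\begin{prop}\label{prop:final}
Let $V$ be smooth, with $P=P(V)>\max V$ and with a unique equilibrium state $\mu$. Then $(f,\mu)$ has a discrete Ruelle spectrum outside the radius $e^{-(P-\max V)/2}$.
\end{prop}

We keep these assumptions until the end of the paper.

\subsection{The equilibrium state as a limit}
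Consider the measures
\[
 \nu_n=e^{S_nV}\sum_{p,q}\bigl|\dd(x_p\circ f^{-1})\wedge\dd(x_q\circ f^n)\bigr|,
\]
and let $Z_n$ be the mass of $\nu_n$. The forms $\dd x_p$ span each cotangent plane. So the density of $\nu_n$ is comparable to $e^{S_nV}\|Df^n\|$, with uniform constants.

\begin{lem}\label{lem:limit}
We have $\frac1n\log Z_n\to P$, and the probability measures $\frac1{nZ_n}\sum_{t<n}f^t_*\nu_n$ converge weakly to $\mu$.
\end{lem}

\begin{proof}
The upper bound on $Z_n$ is Corollary~\ref{cor:upper}. For the lower bound, let $\Lambda$ be a hyperbolic set given by (b) for $\mu$. Let $y\in\Lambda$, and let $\eta$ be small. In a chart, consider a segment of length $\eta$ parallel to the unstable direction at $y$, with midpoint within $\eta/C$ of $y$. By the graph transform, it contains a subarc in $B_{[0,n]}(y,\eta)$ whose image under $f^n$ has length at least $\eta/C$. Hence the integral of $\|Df^n\|$ over this Bowen ball is bounded below, independently of $n$ and $y$. Sum over separated subsets of $\Lambda$, and let $\eta\to0$. We get $\liminf\frac1n\log Z_n\ge P-\epsilon$, where $\epsilon>0$ is arbitrary.

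Let $\bar\mu$ be a limit point of the averages. It is invariant. For continuous $V'$, Jensen's inequality gives
\[
 \frac1n\log Z_n+\frac1{nZ_n}\int S_nV'\dd\nu_n\le\frac1n\log\int e^{S_nV'}\dd\nu_n .
\]
By Corollary~\ref{cor:upper}, we deduce $P+\int V'\dd\bar\mu\le P(V+V')$. By (a), $\bar\mu$ is an equilibrium state of $V$. Hence $\bar\mu=\mu$.
\end{proof}

\subsection{Meromorphic extension}

\begin{proof}[Proof of Proposition~\ref{prop:final}]
Choose $\epsilon<(P-\max V)/40$, so that $z_0=e^{-mP}$ is smaller than $R_0$. We use Section~\ref{sec:renewal} with $j=0$, and we sum over $p$ and $q$.

By \eqref{eq:crofton}, \eqref{eq:renewal} and Proposition~\ref{prop:fredholm}, the series $\sum Z_{Nm}z^N$ is meromorphic in $|z|<R_0$. So is
\[
 \mathcal N(z)=\sum_{N\ge1}NZ_{Nm}z^N .
\]
This series has nonnegative coefficients, and its radius of convergence is $z_0$ by Lemma~\ref{lem:limit}. By Pringsheim's theorem, $z_0$ is a pole. Hence $\mathcal N(z)\to\infty$ as $z$ increases to $z_0$.

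We now insert the two observables. For $\phi\in C^\infty(M)$, define $G^\phi(s)$ like $G(s)$, but with the weight $g_{\phi e^V}$ for the first letter of $s$. Apply \eqref{eq:renewal} to
\[
 \bG=\begin{pmatrix}zG&z'G^\phi&0\\0&z'G&zG^\psi\\0&0&zG\end{pmatrix}.
\]
By \eqref{eq:crofton}, the upper right entry of the left-hand side is $\delta^{-2}$ times
\[
 \boZ_{\phi,\psi}(z,z')=\sum_{N\ge1}\ \sum_{0\le a<a+b<N}z^{N-b}(z')^b\int\phi\circ f^{am}\cdot\psi\circ f^{(a+b)m}\dd\nu_{Nm}.
\]
Each entry of a product of $l$ matrices $\bG$ is bounded by $Cl^2\max(|z|,|z'|)^l\prod\bar g$. So, by Proposition~\ref{prop:cluster}, the objects $\boK$, $\mathbf a$, $\mathbf b$ and $\mathbf e$ are again holomorphic for $|z|,|z'|<R_0$.

The operator $(1-\boK)^{-1}$ is upper triangular, with diagonal entries $\boR(z)$, $\boR(z')$, $\boR(z)$. When we expand the right-hand side of \eqref{eq:renewal}, the factor $\boR(z')$ occurs at most once in each term, with $\phi$ on its left and $\psi$ on its right. Set $z'=\zeta z$ and divide by $\mathcal N(z)$. For some integer $k\ge0$, we obtain
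\begin{equation}\label{eq:shape}
 \frac{\boZ_{\phi,\psi}(z,\zeta z)}{\mathcal N(z)}=\frac{F_{\phi,\psi}(z,\zeta)+\sum_{p,q}\langle A^{p}_\phi(z,\zeta),\boR(\zeta z)B^{q}_\psi(z,\zeta)\rangle}{(z-z_0)^k}.
\end{equation}
Here $F$, $A^p$ and $B^q$ are holomorphic near $\{z_0\}\times\{|\zeta|<R_0/z_0\}$. Moreover, $A^p_\phi$ is linear in $\phi$ and $B^q_\psi$ is linear in $\psi$.

Fix $0\le i<m$. We average \eqref{eq:shape} over the pairs $(\phi\circ f^t,\psi\circ f^{t+i})$ for $0\le t<m$. For $b\ge1$, Lemma~\ref{lem:limit} gives
\[
 \frac1{NZ_{Nm}}\cdot\frac1m\sum_{t<m}\ \sum_{0\le a<N-b}\int\phi\circ f^{am+t}\cdot\psi\circ f^{(a+b)m+t+i}\dd\nu_{Nm}\longrightarrow C_{bm+i}(\phi,\psi)
\]
as $N\to\infty$, and these quantities are bounded by $\|\phi\|_\infty\|\psi\|_\infty$. Since $\mathcal N(z)\to\infty$, for $|\zeta|<1$ the average of \eqref{eq:shape} converges to
\begin{equation}\label{eq:series}
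 \sum_{b\ge1}C_{bm+i}(\phi,\psi)\,\zeta^b
\end{equation}
as $z$ increases to $z_0$.

For small $\zeta$, the series \eqref{eq:series} is therefore the constant term of the Laurent expansion of this average at $z=z_0$. To compute it, we differentiate the numerators $k$ times in $z$. The result is a holomorphic function of $\zeta$ on $\{|\zeta|<R_0/z_0\}$, plus finitely many terms of the form
\[
 \langle\tilde A_\phi(\zeta),\boR^{(l)}(\zeta z_0)\tilde B_\psi(\zeta)\rangle,\qquad l\le k,
\]
where $\tilde A_\phi$ and $\tilde B_\psi$ are holomorphic on the same disk and linear in $\phi$ and $\psi$. By Proposition~\ref{prop:fredholm}, the series \eqref{eq:series} extends meromorphically to this disk. Its poles lie in a discrete set, and have orders with bounds, which do not depend on $\phi$ and $\psi$. The coefficients of its polar parts are bilinear forms of finite rank.

Put $\zeta=\xi^m$, multiply by $\xi^i$ and sum over $i$. The series $\sum_nC_n(\phi,\psi)\xi^n$ then has the same properties in the disk
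\[
 |\xi|<(R_0/z_0)^{1/m}=\exp\Bigl(\frac{P-\max V}2-20\epsilon\Bigr).
\]
This series does not depend on any of our choices, and $\epsilon$ is arbitrarily small. Let $\Res$ be the set of inverses of the points of $\{|\xi|<e^{(P-\max V)/2}\}$ which are poles for some $\phi$ and $\psi$. Since correlations are bounded, these numbers have modulus at most $1$. Cauchy's formula gives the expansion of Definition~\ref{def:spectrum}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}, and hence of Theorem~\ref{thm:mme}.

\end{document}
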